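\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[2]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Asymptotic stability for the half-wave equation]{Asymptotic stability of fast solitons for the cubic half-wave equation on $\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35B40, 35Q51, 35Q55, 37K40}
\keywords{Half-wave equation; Szeg\H{o} equation; soliton; asymptotic stability; internal mode}

\begin{abstract}
We consider the focusing cubic half-wave equation
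\[ i\partial_tu=|D|u-|u|^2u,\qquad x\in\R, \]
a non-dispersive equation which, near speed one, is a Hamiltonian perturbation of the cubic Szeg\H{o} equation. We prove that its solitons of speed close to one are asymptotically stable in the energy space. Every small $H^{1/2}$ perturbation converges, locally in $H^{1/2}$ and up to phase and translation, to a soliton with a definite speed and frequency. No decay and no additional regularity are assumed.
\end{abstract}

\maketitle

\section{Introduction}

The usual reason for a soliton to be asymptotically stable is \emph{dispersion}: a small perturbation spreads out and decays, and its nonlinear effects die away. G\'erard and Grellier \cite{GG10} introduced the cubic Szeg\H{o} equation as a model with no dispersion at all. On the line it reads
\begin{equation}\label{szego}
i\partial_tu=\Pi(|u|^2u),
\end{equation}
where $\Pi$ is the projector onto the Hardy space $L^2_+$ of functions with positive frequencies. Pocovnicu \cite{Po1} classified its solitons and proved their orbital stability. Equation \eqref{szego} is integrable, and explicit formulas give access to its long time behavior \cite{Po2,GP,GG26}. In \cite{Po3}, Pocovnicu left the integrable setting and followed a soliton through a Toeplitz potential of size $\eps$, for times up to about $\eps^{-1/2}\log(1/\eps)$. This raises a general question. What happens to a soliton as $t\to\infty$, when neither dispersion nor integrability is available?

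In this paper we answer this question for the perturbation of \eqref{szego} that has been studied most, the \emph{focusing cubic half-wave equation}
\begin{equation}\label{HW}
i\partial_tu=|D|u-|u|^2u,\qquad D=-i\partial_x,\quad (t,x)\in\R\times\R .
\end{equation}
It is locally well-posed in $H^s$ for $s\ge\frac12$, with continuous dependence on the data, and a solution extends as long as its $H^{1/2}$ norm is bounded \cite{GG12,KLR}. Its linear flow translates positive frequencies to the right and negative frequencies to the left, so linear waves do not decay. The Szeg\H{o} equation is its resonant system \cite{GG12,Po4}.

A \emph{soliton} of speed $\beta$ and frequency $\omega>0$ is a solution of the form $e^{i\omega t}\Phi(x-\beta t)$. Solitons exist for all $|\beta|<1$ \cite{KLR}. G\'erard, Lenzmann, Pocovnicu and Rapha\"el \cite{GLPR} showed that for $\beta$ close to $1$ they form a branch bifurcating from the Szeg\H{o} soliton:
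\begin{equation}\label{branch}
\Phi_{\beta,\omega}(x)=\omega^{\frac12}Q^{\beta}\Big(\frac{\omega x}{1-\beta}\Big),\qquad
Q^\beta\longrightarrow Q_+(x):=\frac{i}{x+\frac i2}\quad\text{as }\beta\to1 .
\end{equation}
We reconstruct this branch in Section \ref{sec2}. Our main result is the following.

\begin{theorem}\label{main}
There exists $\beta_*\in(0,1)$ such that for every $\beta\in(\beta_*,1)$ there are $\delta_0,C>0$ with the following property. Let
\[ \delta:=\|u_0-\Phi_{\beta,1}\|_{H^{1/2}}\le\delta_0 .\]
Then the solution of \eqref{HW} with $u(0)=u_0$ is global, and there exist numbers $\beta_+,\omega_+$ and $C^1$ functions $\xi,\theta$ such that
\[ r(t):=e^{-i\theta(t)}u\big(t,\cdot+\xi(t)\big)-\Phi_{\beta_+,\omega_+} \]
satisfies
\[ \sup_{t\in\R}\|r(t)\|_{H^{1/2}}+|\beta_+-\beta|+|\omega_+-1|\le C\delta .\]
Moreover, as $t\to+\infty$, we have $\dot\xi(t)\to\beta_+$, $\dot\theta(t)\to\omega_+$, and
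\begin{equation}\label{conv}
\|\chi\, r(t)\|_{H^{1/2}}\longrightarrow0\qquad\text{for every }\chi\in C_c^\infty(\R).
\end{equation}
\end{theorem}

The symmetries of \eqref{HW} give the same result for all $\omega>0$, for $\beta$ close to $-1$, and for $t\to-\infty$. The cut-off in \eqref{conv} cannot be removed. Indeed, if $r(t)\to0$ in $H^{1/2}$, then orbital stability, applied backward in time, shows that $u$ is a soliton. In particular, a solution near $\Phi_{\beta,1}$ whose trajectory is precompact up to phase and translation is itself a soliton. The theorem does not describe the radiation that has left the soliton, and it says nothing about slow solitons.

We are not aware of an earlier asymptotic stability result for \eqref{HW}. Previous work on its long time dynamics includes the absence of small data scattering \cite{BGLV}, a two-soliton with a transient turbulent regime \cite{GLPR}, and solutions with infinite cascades \cite{Chen}. These results show that small solutions need not behave linearly. The radiation in Theorem \ref{main} may contain other solitons, and it cannot be treated as a perturbation of a free wave.

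The proof has a spectral part and a nonlinear part. For the Szeg\H{o} equation, Pocovnicu \cite[Section 5]{Po3} found that, off a subspace of complex dimension two, a Blaschke product conjugates the linearized operator to $D+1$. This gives coerciveness. It also produces a resonance at the edge of the continuous spectrum, which a perturbation may turn into an internal mode. We show that the outcome is decided by the mass of the soliton:
\[ \|Q^\beta\|_{L^2}^2-\|Q_+\|_{L^2}^2\sim-2\pi\eta\log\frac1\eta,\qquad \eta=\frac{1-\beta}{1+\beta}. \]
Because this is negative, the resonance disappears and leaves no eigenvalue behind.

In the nonlinear part we use a localized momentum, which is almost monotone in every frame moving slower than the linear waves. Monotonicity as a route to asymptotic stability in the energy space goes back to Martel and Merle \cite{MM}, and was used for a nonlocal equation by Kenig and Martel \cite{KM}. Pairing a virial estimate at a large scale with a separate local estimate follows Kowalczyk, Martel and Mu\~noz \cite{KMM} and Cuccagna and Maeda \cite{CM}. The difficulty here is that $|D|$ is not smooth at frequency zero. A virial estimate at scale $R$ then has a low frequency error which is as large as its main term, and we obtain no integrated decay at a fixed scale. Instead, we propagate the low frequencies for a long time by Duhamel's formula, and bound this error by the radiation at much larger scales. The result is a homogeneous inequality linking all scales as $t\to\infty$, whose only solution is zero.

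The paper is organized as follows. In Section \ref{sec2} we construct the solitons and expand their mass. In Section \ref{sec3} we reparametrize the flow. In Section \ref{sec4} we exclude eigenvalues and resonances. Section \ref{sec5} contains the main estimates, and Section \ref{sec6} the proof of Theorem \ref{main}.

\section{Manifold of solitons}\label{sec2}

We write $\jb{f,g}=\operatorname{Re}\int f\bar g$, $\jb x=(1+x^2)^{1/2}$, $\hat f(\sigma)=\int fe^{-ix\sigma}dx$, $\|f\|=\|f\|_{L^2}$, $N(f)=|f|^2f$, and
\[ [f]^2=\jb{|D|f,f}=\frac1{2\pi}\iint\frac{|f(x)-f(y)|^2}{(x-y)^2}\,dx\,dy .\]
Replacing $u(t,x)$ by $u(t,\beta t+(1-\beta)x)$, we transform \eqref{HW} into
\begin{equation}\label{eq}
i\partial_tu=\A u-N(u),\qquad \A=\frac{|D|-\beta D}{1-\beta}.
\end{equation}
We work with \eqref{eq} from now on. The symbol $a(\sigma)$ of $\A$ equals $\sigma$ for $\sigma>0$ and $|\sigma|/\eta$ for $\sigma<0$. The mass is conserved, and so are
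\[ E(u)=\frac12\jb{\A u,u}-\frac14\int|u|^4,\qquad P(u)=\frac12\jb{Du,u}. \]
We set $\ell=\eta\log(1/\eta)$.

We start with the limit $\eta=0$. Let $B=1-Q_+=\frac{x-i/2}{x+i/2}$. From $DQ_+=Q_+^2$ and $|Q_+|^2=Q_++\bar Q_+$ we get
\begin{gather}
(D+1)Q_+=\Pi N(Q_+),\qquad \int N(Q_+)=\|Q_+\|^2=2\pi,\notag\\
(D-2|Q_+|^2)(B^2h)=B^2Dh,\qquad Q_+^2\bar B^2=\bar Q_+^2 .\label{blaschke}
\end{gather}
Let $V_+f=2|Q_+|^2f+Q_+^2\bar f$, and let $\Ll_+=D+1-\Pi V_+$ on $L^2_+$. The next lemma is essentially contained in \cite[Section 5]{Po3}.

\begin{lemma}\label{Lplus}
Let $\K=\operatorname{span}_\C\{Q_+,Q_+^2\}$. Then $L^2_+=B^2L^2_+\oplus\K$, and both summands are invariant under $\Ll_+$. We have $\Ll_+(B^2h)=B^2(D+1)h$, and $(i\Ll_+)^2=0$ on $\K$. The kernel of $\Ll_+$ is $\operatorname{span}_\R\{iQ_+,Q_+'\}$.
\end{lemma}

\begin{proof}
A function of $L^2_+$ is orthogonal to $\K$ exactly when it has a double zero at $i/2$. The formula for $\Ll_+(B^2h)$ follows from \eqref{blaschke}. Since $\Ll_+$ is symmetric, $\K$ is invariant. The function $\omega^{1/2}Q_+(\omega x/(1-c))$ solves $((1-c)D+\omega)f=\Pi N(f)$. Differentiating in the phase, the position, $c$ and $\omega$ at $(c,\omega)=(0,1)$, we obtain the real basis
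\[ iQ_+,\qquad Q_+'=iQ_+^2,\qquad \tfrac12Q_+^2-Q_+,\qquad \tfrac12(Q_+^2-Q_+) \]
of $\K$. Its images under $\Ll_+$ are $0$, $0$, $DQ_+$ and $-Q_+$.
\end{proof}

For $p=(c,\omega)$ near $p_0=(0,1)$, the function $e^{i\omega t}Q_p(x-ct)$ solves \eqref{eq} when
\begin{equation}\label{profile}
(\A-cD+\omega)Q_p=N(Q_p).
\end{equation}
We write $Q=Q_{p_0}$, which is the function $Q^\beta$ of \eqref{branch}, and
\[ e(p)=(e_1,e_2,e_3,e_4)=(iQ_p,\ Q_p',\ \partial_cQ_p,\ \partial_\omega Q_p). \]

\begin{proposition}\label{solitons}
For small $\eta$ there is a smooth family $Q_p$ of solutions of \eqref{profile} with the following properties.
\begin{enumerate}
\item[(i)] Uniformly in $\eta$, $|Q|+|Q'|\lesssim\jb x^{-1}$ and $|Q-Q_+|\lesssim\min(\ell,\jb x^{-1})$. As $\eta\to0$, $e(p_0)$ converges in $L^2$ to a real basis of $\K$.
\item[(ii)] $\|Q\|^2=2\pi-2\pi\ell+o(\ell)$ as $\eta\to0$.
\item[(iii)] For fixed $\eta$, $|\partial_p^\gamma\partial_x^kQ_p|\lesssim\jb x^{-2-\min(k,1)}$ for $|\gamma|,k\le2$.
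\item[(iv)] $Q_p(x/(1-\beta))=\Phi_{\beta+(1-\beta)c,\omega}(x)$, and $p\mapsto(E(Q_p),P(Q_p))$ is injective.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal X$ be the real Banach space of $C^1$ functions with $f(-x)=\bar f(x)$, with norm $\sup\jb x^{2/3}(|f|+|f'|)$. Let $\mathcal Y=\{f:\jb xf\in H^1\}$. The map $N:\mathcal X\to\mathcal Y$ is smooth. Set
\[ m_\eta=(a(\sigma)-c\sigma+\omega)^{-1},\qquad m_0=\mathbf 1_{\sigma>0}\,m_\eta .\]
These symbols are bounded in $L^2$, and $m_\eta$, $\sigma m_\eta$, $m_0$, $\sigma m_0$ are bounded in $L^\infty$ and in total variation. Also $|m_\eta-m_0|\lesssim\eta/(\eta+|\sigma|)$. We estimate the $L^1$ norm and the total variation of the Fourier transforms, and find for $k=0,1$
\begin{equation}\label{mult}
\begin{aligned}
|\partial_x^km_\eta(D)f|+|\partial_x^km_0(D)f|&\lesssim\jb x^{-1}\|f\|_{\mathcal Y},\\
|\partial_x^k(m_\eta-m_0)(D)f|&\lesssim\min(\ell,\jb x^{-1})\|f\|_{\mathcal Y}.
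\end{aligned}
\end{equation}
The same bounds hold for the derivatives of the symbols in $p$. So the equation $f=m_\eta(D)N(f)$ in $\mathcal X$ depends smoothly on $p$, and continuously on $\eta\ge0$. Its linearization at $(\eta,p,f)=(0,p_0,Q_+)$ is $I-m_0(D)V_+$. The operator $m_0(D)V_+$ is compact on $\mathcal X$, since it gains decay and maps into $H^2$. By Lemma \ref{Lplus} the linearization is injective, because $iQ_+$ and $Q_+'$ have the opposite symmetry. The implicit function theorem gives $Q_p$ and the convergence of $e(p_0)$, and \eqref{mult} gives the first bound in (i).

Now let $p=p_0$, and write
\[ Q-Q_+=\varphi+\psi,\qquad \varphi=(m_\eta-m_0)(D)N(Q),\qquad \psi=m_0(D)\big(N(Q)-N(Q_+)\big). \]
By \eqref{mult}, $\|N(Q_++\varphi)-N(Q_+)\|_{\mathcal Y}\lesssim\ell$. Inverting the linearization, we get $\|\psi\|_{\mathcal X}\lesssim\ell$. This completes (i), and shows that
\[ \Ll_+\psi=\Pi V_+\varphi+O_{L^2}(\ell^2). \]
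The function $\varphi$ has negative frequencies, and $\|\varphi\|^2\lesssim\eta$. Recall that $Q_+=-\Ll_+(\frac12+x\partial_x)Q_+$. Hence
\[ \|Q\|^2-2\pi=2\jb{\psi,Q_+}+O(\eta)=-2\jb{\varphi,G}+O(\eta), \]
where $G=V_+(\frac12+x\partial_x)Q_+=(\frac32+x\partial_x)N(Q_+)$. We have $\hat G(0)=\pi$, and $\widehat{N(Q)}$ converges uniformly to $\widehat{N(Q_+)}$, which equals $2\pi$ at the origin. Therefore
\[ \jb{\varphi,G}=\frac1{2\pi}\operatorname{Re}\int_{-\infty}^0\frac{\eta}{\eta+|\sigma|}\,\widehat{N(Q)}\,\overline{\hat G}\,d\sigma=\pi\ell+o(\ell), \]
which proves (ii).

For fixed $\eta>0$, the derivatives $m_\eta''$ and $(\sigma m_\eta)'''$ are finite measures. So $|m_\eta(D)f|\lesssim\jb x^{-2}$ when $\jb x^2f\in L^2$, and $|\partial_xm_\eta(D)f|\lesssim\jb x^{-3}$ when $\jb x^3f\in H^1$. Using this repeatedly in $Q_p=m_\eta(D)N(Q_p)$ and in its derivatives gives (iii).

The first claim in (iv) follows from scaling and local uniqueness. It implies $P(Q_p)=\omega P(Q_{(c,1)})>0$. Pairing \eqref{profile} with $(\frac12+x\partial_x)Q_p$ gives $E(Q_p)=cP(Q_p)$. So $E$ and $P$ determine $c$ and $\omega$.
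\end{proof}

\section{Reparametrized evolution}\label{sec3}

Let $\Ll f=(\A+1)f-2|Q|^2f-Q^2\bar f$. We use the two weighted norms
\[ \|f\|_\circ=\|\jb x^{-3/5}f\|,\qquad \|f\|_*=\|\jb x^{-7/5}f\| .\]
If $f$ has only negative frequencies, then
\begin{equation}\label{neg}
\|f\|_\circ^2\lesssim\ell\,\big(\eta^{-1}[f]^2+\|f\|^2\big).
\end{equation}
To see this, bound the frequencies $|\sigma|\le1$ in $L^\infty$ by the Cauchy--Schwarz inequality, and the others in $L^2$.

\begin{lemma}\label{coercive}
For small $\eta$, if $f\in H^{1/2}$ and
\begin{equation}\label{orth}
\jb{f,ie_j(p_0)}=0,\qquad j=1,\dots,4,
\end{equation}
then $\jb{\Ll f,f}\gtrsim\|f\|_{H^{1/2}}^2$.
\end{lemma}

\begin{proof}
Write $f=B^2h+k+f_-$, with $h\in L^2_+$, $k\in\K$ and $f_-\perp L^2_+$. By \eqref{orth} and Proposition \ref{solitons}(i), $\|k\|=o(1)\|f\|$. By the same proposition, Lemma \ref{Lplus} and \eqref{neg},
\[ \jb{\Ll f,f}=(1+o(1))\big([h]^2+\|h\|^2+\eta^{-1}[f_-]^2+\|f_-\|^2\big).\qedhere \]
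\end{proof}

Except in the proof of Proposition \ref{spectral}, we now fix a small $\eta$, and all constants may depend on it. We decompose the flow by symplectic orthogonality, as in \cite{HZ,Po3}.

\begin{lemma}\label{modulation}
Let $\|u(0)-Q\|_{H^{1/2}}\le\delta$, with $\delta$ small. Then the solution of \eqref{eq} is global, and there are $C^1$ functions $\theta,\xi,p$ such that
\[ u(t,x)=e^{i\theta}(Q_p+w)(t,x-\xi),\qquad \jb{w,ie_j(p)}=0,\qquad \|w\|_{H^{1/2}}+|p-p_0|\lesssim\delta .\]
With $\mu=(\dot\theta-\omega,\,c-\dot\xi,\,\dot c,\,\dot\omega)$, we have
\begin{gather}
i\partial_tw=(\A-\dot\xi D+\dot\theta)w-\big(N(Q_p+w)-N(Q_p)\big)-i\mu\cdot e(p),\label{eqw}\\
|\mu|\lesssim\delta\|w\|_* .\label{mu}
\end{gather}
\end{lemma}

\begin{proof}
The matrix $\jb{e_j,ie_k}$ is invertible, since $\K$ is a complex subspace. So the decomposition exists while $u$ is close to the orbit of $Q$. As $\jb{e_1,ie_2}=0$, the block of this matrix with $j\le2<k$ is invertible too. Up to signs, it is the Jacobian of $p\mapsto(\frac12\|Q_p\|^2,P(Q_p))$. Since $\jb{w,Q_p}=\jb{w,DQ_p}=0$, conservation of mass and momentum gives
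\[ |p(t)-p(0)|\lesssim\|w(t)\|_{H^{1/2}}^2+\|w(0)\|^2_{H^{1/2}} .\]
We expand the conserved quantity $E-c(0)P+\frac12\omega(0)\|\cdot\|^2$ around its critical point $Q_{p(0)}$. Lemma \ref{coercive} then gives $\|w(t)\|_{H^{1/2}}\lesssim\delta$, and a continuity argument extends this to all times.

Equation \eqref{eqw} is a direct computation. We pair it with $e_j(p)$ and use the orthogonality conditions. The linear term vanishes, because the linearized operator at $Q_p$ maps each $e_j$ into the real span of $Q_p$ and $DQ_p$. The nonlinear terms are bounded by $\int(\jb x^{-4}|w|^2+\jb x^{-2}|w|^3)\lesssim\delta\|w\|_*$, and the remaining terms by $\delta|\mu|$. This proves \eqref{mu}.
\end{proof}

\section{Spectral properties of the linearized operator}\label{sec4}

The function $e^{-i\tau t}f+e^{i\tau t}g$ solves $i\partial_tw=\Ll w$ when
\begin{equation}\label{eig}
\begin{aligned}
(\A+1-\tau)f&=2|Q|^2f+Q^2\bar g=:h_1,\\
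(\A+1+\tau)g&=2|Q|^2g+Q^2\bar f=:h_2 .
\end{aligned}
\end{equation}
We consider solutions in the class $\mathcal D=\{f\in L^2_{\rm loc}:[f]<\infty\}$, which contains the constants. Comparing the mean values of $f$ on dyadic intervals gives the Poincar\'e inequality
\begin{equation}\label{poincare}
\frac1L\int_{-L}^L|f|^2\lesssim\int_{-1}^1|f|^2+\log^2L\iint_{[-L,L]^2}\frac{|f(x)-f(y)|^2}{(x-y)^2},\qquad L\ge2 .
\end{equation}

\begin{proposition}\label{spectral}
Let $\eta$ be small enough, and let $\tau\ge0$. Suppose that $f,g\in\mathcal D$ solve \eqref{eig}, and that $f+g$ and $i(f-g)$ satisfy \eqref{orth}. Then $f=g=0$.
\end{proposition}

\begin{proof}
Otherwise there are solutions with $\|f\|_\circ^2+\|g\|_\circ^2=1$ along a sequence $\eta\to0$. We may assume that $\tau\to\tau_*\in[0,\infty]$, and that either $\tau>1$ or $\tau\le1$ along the whole sequence. Constants in this proof are uniform in $\eta$.

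By Proposition \ref{solitons} and \eqref{poincare}, $\jb x^3h_j\in L^2$ and $\|\jb xh_j\|\lesssim1$. In particular $g\in H^1$ and $\|g\|\lesssim1$. For $\sigma\neq0$ we have $(a(\sigma)+1-\tau)\hat f=\hat h_1$.

If $\tau<1$, then $f\in H^1$. If $\tau=1$, the condition $[f]<\infty$ forces $\hat h_1(0)=0$, so $f$ is a constant plus an $H^1$ function. In both cases we may pair \eqref{eig} with $(f,g)$. With $\kappa=1-\tau$, and with $\kappa\|f\|^2$ read as $0$ when $\kappa=0$, we obtain
\begin{equation}\label{form}
\jb{\A f,f}+\jb{(\A+2)g,g}-\mathcal V_Q+\kappa\|f\|^2-\kappa\|g\|^2=0,
\end{equation}
where $\mathcal V_Q=2\int|Q|^2(|f|^2+|g|^2)+2\operatorname{Re}\int Q^2\bar f\bar g$.

\smallskip
\noindent\emph{Case 1: $\tau>1$, or $\tau_*<1$.} We claim that
\begin{equation}\label{bounded}
\jb{\A f,f}+\jb{\A g,g}+\|f\|^2+\|g\|^2\lesssim1 .
\end{equation}
If $\tau_*<1$, this follows from \eqref{form}. If $\tau>1$, then $\hat h_1$ must vanish at the two zeros of $a(\sigma)+1-\tau$. Hardy's inequality on each half-line gives $\|f\|\lesssim\|\hat h_1'\|\lesssim1$. (An additive constant in $f$ is excluded by the equation.) Since $\hat h_j\in H^3$, we also have $xf,xg\in H^1$. We may therefore pair \eqref{eig} with $(\frac12+x\partial_x)(f,g)$. The terms containing $\tau$ vanish, and we get
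\[ \jb{\A f,f}+\jb{\A g,g}\lesssim\int|xQQ'|(|f|^2+|g|^2)\lesssim1 .\]

By \eqref{bounded}, a subsequence converges weakly in $H^{1/2}$ and strongly in $\|\cdot\|_\circ$. The limit is nonzero, and it lies in $L^2_+\times L^2_+$ by \eqref{neg}. We test \eqref{eig} against Schwartz functions with positive frequencies. This shows that $\tau_*<\infty$, and that the limit solves the system \eqref{eig} associated with $\Ll_+$. We apply Lemma \ref{Lplus}. The components in $B^2L^2_+$ vanish, because $D$ has no eigenvalue. The components in $\K$ vanish by nilpotency if $\tau_*>0$, and by \eqref{orth} if $\tau_*=0$. This is a contradiction.

\smallskip
\noindent\emph{Case 2: $\tau\le1$ and $\kappa\to0$.} Write
\[ f=B^2(z+f_1)+k_1+f_-,\qquad g=B^2g_1+k_2+g_-. \]
Here $z\in\C$, $k=(k_1,k_2)\in\K^2$, $g_1\in L^2_+$ and $g_-\perp L^2_+$. The functions $f_1$ and $f_-$ have respectively positive and negative frequencies, up to additive constants chosen so that they have mean zero on $[-1,1]$. Put
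\[ \E_+=[f_1]^2+[g_1]^2+\|g_1\|^2,\qquad \E_-=\eta^{-1}\big([f_-]^2+[g_-]^2\big)+\|g_-\|^2 .\]
By \eqref{poincare} and \eqref{neg},
\[ \|f_1\|_\circ^2\lesssim\E_+,\qquad \|f_-\|_\circ^2\lesssim\eta\E_-,\qquad \|g_-\|_\circ^2\lesssim\ell\E_- .\]
By Proposition \ref{solitons}(i),
\begin{equation}\label{dV}
\big||Q|^2-|Q_+|^2\big|+|Q^2-Q_+^2|\lesssim\eta^{3/4}\jb x^{-6/5}.
\end{equation}

We first test \eqref{eig} against $\K^2$. When $Q$ is replaced by $Q_+$, the terms containing $B^2$ do not contribute, by \eqref{blaschke}. The limiting system is invertible on $\K^2$ at $\tau=1$, by nilpotency. Hence
\begin{equation}\label{kest}
|k|^2\lesssim\kappa^2\|f\|^2+\ell\E_-+\eta^{3/2}|z|^2+(\eta^{3/2}+\kappa^2)(\E_++\E_-).
\end{equation}

Next we evaluate \eqref{form} with $Q$ replaced by $Q_+$. By \eqref{blaschke}, the positive frequency parts contribute $[f_1]^2+[g_1]^2+2\|g_1\|^2+O(|k|^2)$. The coupling of $z$ with $g_-$ is a multiple of $z\int Q_+^2g_-$. Since $\int Q_+^2=0$, it is $O(|z|[g_-])$. The coupling of $z$ with $f_-$ is $O(|z|[f_-])$. All the other couplings with $f_-$ and $g_-$ are $O((\E_+^{1/2}+|k|)(\ell\E_-)^{1/2}+\ell\E_-)$. Thus
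\[ \jb{\A f,f}+\jb{(\A+2)g,g}-\mathcal V_{Q_+}\ge\tfrac12(\E_++\E_-)-C|k|^2-C\eta|z|^2 .\]
Finally, since $|B|=1$, estimate \eqref{dV} and Proposition \ref{solitons}(ii) give
\begin{align*}
\mathcal V_{Q_+}-\mathcal V_Q&\ge2\big(\|Q_+\|^2-\|Q\|^2\big)|z|^2-C\eta^{3/2}|z|^2-\tfrac18(\E_++\E_-+|k|^2)\\
&=(4\pi+o(1))\,\ell\,|z|^2-\tfrac18(\E_++\E_-+|k|^2).
\end{align*}
We insert the last two estimates and \eqref{kest} into \eqref{form}. As $\eta=o(\ell)$, we obtain
\[ \E_++\E_-+\kappa\|f\|^2+\ell|z|^2\le0 .\]
Then $k=0$ by \eqref{kest}, so $f=g=0$, again a contradiction.
\end{proof}

To state a quantitative form of this result, we introduce scale invariant local norms. Let $b(x)=\jb x^{-7/8}$. For $R\ge1$, set
\[ X_R(f)=\|b\,f(R\,\cdot)\|_{H^{1/2}},\quad Y_R(f)=\|b\,f(R\,\cdot)\|,\quad Z_R(f)^2=\sum_{j\ge0}2^{-3j/4}X_{2^jR}(f)^2 .\]
Multiplication by a bounded Lipschitz function is bounded on $H^{1/2}$. Hence these norms change by a bounded factor when $R$ is doubled, and
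\begin{equation}\label{Xfacts}
X_R\lesssim\|f\|_{H^{1/2}},\qquad X_{2^jR}\lesssim2^{7j/8}X_R,\qquad Y_R^2\le R^{-1}\|f\|^2 .
\end{equation}
The Gagliardo--Nirenberg inequality on unit intervals, summed with the weight $b^2$ and rescaled, gives
\begin{equation}\label{GN}
\int b(x/R)^2|f|^4\lesssim\|f\|^2X_R^2 .
\end{equation}
The double integral in \eqref{poincare} is $O(X_R^2)$ when $L\le R$, and
\begin{equation}\label{tail}
\frac1L\int_{-L}^L|f|^2\lesssim(L/R)^{7/4}X_R^2\quad\text{when }L\ge R .
\end{equation}
Comparing mean values again, we also have $\|f\|_*\lesssim\log(2R)\,X_R$.

\begin{lemma}\label{quant}
For every $\eps>0$ there are $\rho,C_\eps$ such that, for all $R\ge\rho$, $\tau\ge0$ and $f,g\in H^{1/2}$,
\[ \|f\|_*^2+\|g\|_*^2\le\eps\big(X_R(f)^2+X_R(g)^2\big)+C_\eps\mathcal R^2 .\]
Here $\mathcal R^2$ is the sum of the squared $H^{-2}(-\rho,\rho)$ norms of the errors in \eqref{eig}, and of the squared errors in \eqref{orth} for $f+g$ and $i(f-g)$.
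\end{lemma}

\begin{proof}
Otherwise there is a sequence with $R\ge\rho\to\infty$, $\|f\|_*^2+\|g\|_*^2=1$, $X_R(f)+X_R(g)$ bounded, and $\mathcal R\to0$. By \eqref{poincare} and \eqref{tail}, the tails of $f$ and $g$ are uniformly small in $\|\cdot\|_*$. So a subsequence converges in this norm to a nonzero element of $\mathcal D^2$. For $\psi\in C_c^\infty$, both $\A\psi$ and $e_j$ are $O(\jb x^{-2})$, so pairings with them pass to the limit. If $\tau\to\infty$, dividing the equations by $\tau$ shows that the limit is zero. If $\tau$ has a finite limit, we contradict Proposition \ref{spectral}.
\end{proof}

\section{Main estimates}\label{sec5}

Let $u$ and $w$ be as in Lemma \ref{modulation}. From now on $X_R,Y_R,Z_R$ are the norms of $w(t)$. We use a small parameter $\eps$, which will be fixed in Section \ref{sec6}. We take $R_0$ large and $\delta$ small in terms of $\eps$. Constants depend on $\eps$ only when this is indicated. The computations below are done for smooth solutions. Their integrated forms extend to $H^{1/2}$ solutions by continuity of the flow.

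\begin{lemma}\label{local}
For every constant $R\ge R_0$ and every compactly supported Lipschitz function $\zeta(t)$,
\[ \int\zeta^2\|w\|_*^2\,dt\le2\eps\int\zeta^2X_R^2\,dt+C_\eps\int\dot\zeta^2\|w\|_*^2\,dt .\]
\end{lemma}

\begin{proof}
By Lemma \ref{modulation},
\[ \|i\partial_tw-\Ll w\|_{H^{-2}(-\rho,\rho)}+\sum_j|\jb{w,ie_j(p_0)}|\le C_\rho\,\delta\|w\|_* .\]
Apply Lemma \ref{quant} to $f=\int e^{i\tau t}\zeta w\,dt$ and $g=\int e^{-i\tau t}\zeta w\,dt$. Integrate over $\tau>0$ and use Plancherel's theorem. The terms containing $\delta$ are absorbed by the left-hand side.
\end{proof}

Let $\phi(x)=\int_0^xb^2$, which is bounded, and define
\[ I_R(t)=\int\phi(x/R)\operatorname{Im}(\bar w\,\partial_xw)\,dx .\]
Then $|I_R|\lesssim\delta^2$. Decomposing $x\phi'(x)$ dyadically gives $|R\partial_RI_R|\lesssim Z_R^2\lesssim\delta^2$.

\begin{proposition}\label{mono}
There is $\gamma_0>0$ with the following property. Let $R(t)\ge R_0$ and $|\dot R|\le1$ on $[t_1,t_2]$. Then
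\begin{equation}\label{M1}
\begin{aligned}
\gamma_0\int_{t_1}^{t_2}\frac{X_R^2}R\,dt\le{}&\big[I_{R(t)}(t)\big]_{t_1}^{t_2}+C\int_{t_1}^{t_2}\frac{Y_R^2+|\dot R|Z_R^2}R\,dt\\
&+\frac{C_\eps}{R(t_1)}+\frac{C_\eps}{R(t_2)} .
\end{aligned}
\end{equation}
The same inequality holds with $Y_R^2+|\dot R|Z_R^2$ replaced by $R^{-1}+|\dot R|^{7/4}$.
\end{proposition}

\begin{proof}
For a real function $\psi$, let $T_\psi=\psi\partial_x+\frac12\psi'$. An integration by parts in the double integral defining $[f]^2$ gives
\begin{gather}
2\jb{\A f,T_\psi f}=\jb{\A f,\psi'f}-\frac1{2\pi(1-\beta)}\iint|f(x)-f(y)|^2k_\psi(x,y),\label{virial}\\
k_\psi(x,y)=\partial_x\partial_y\frac{\psi(x)-\psi(y)}{x-y}=\frac{\psi'(x)+\psi'(y)}{(x-y)^2}-2\,\frac{\psi(x)-\psi(y)}{(x-y)^3}.\notag
\end{gather}
We have $\int|k_\phi(x,y)|\,dy\lesssim\jb x^{-2}$. Indeed, use $\phi'''$ when $|x-y|\le\jb x/2$, and bound the terms separately otherwise. So for $\psi=\phi$ the double integral in \eqref{virial} is $O(\|bf\|^2)$. Moreover,
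\[ \jb{\A f,b^2f}=\jb{\A(bf),bf}-\frac1{2\pi(1-\beta)}\iint\frac{(b(x)-b(y))^2}{(x-y)^2}\operatorname{Re}\big(f(x)\bar f(y)\big). \]
The last kernel is $O(b(x)^2\jb x^{-2})$ for $|x-y|\le\jb x/2$, and $O(b(x)^2\jb y^{-2})$ for the remaining pairs with $|y|\ge|x|$. Since $b\in L^2$, this term is also $O(\|bf\|^2)$. With $\phi_R=\phi(\cdot/R)$, scaling now gives
\[ 2\jb{\A w,T_{\phi_R}w}\ge R^{-1}\big(X_R^2-CY_R^2\big). \]

For fixed $R$ we have $\partial_tI_R=2\jb{i\partial_tw,T_{\phi_R}w}$. We go through the other terms of \eqref{eqw}. The term with $\dot\theta$ vanishes, and the term with $\dot\xi$ is $O(\delta X_R^2/R)$. By \eqref{mu} and Proposition \ref{solitons}(iii), the term with $\mu$ is $O(\|w\|_*^2/R)$. The nonlinear term is the gradient in $w$ of
\[ F(x,w)=\tfrac14|Q_p+w|^4-\tfrac14|Q_p|^4-\operatorname{Re}\big(N(Q_p)\bar w\big). \]
After an integration by parts, its contribution is at most
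\begin{multline*}
C\int\phi_R'\big(|Q_p|^2|w|^2+|w|^4\big)+C\int|\phi_RQ_p'|\big(|Q_p||w|^2+|w|^3\big)\\
\lesssim\frac1R\int\big(\jb x^{-4}|w|^2+b(x/R)^2|w|^4\big)\lesssim\frac{\|w\|_*^2+\delta^2X_R^2}R .
\end{multline*}
Here we used $|\phi_RQ_p'|\lesssim R^{-1}\jb x^{-2}\jb{x/R}^{-1}$ and \eqref{GN}. Therefore
\[ \frac d{dt}I_{R(t)}\ge\frac1R\Big(\frac12X_R^2-CY_R^2-C|\dot R|Z_R^2-C\|w\|_*^2\Big). \]

It remains to absorb $\|w\|_*^2$. Take a partition of unity $\sum\zeta_j^2=1$ with supports of length $T_0$ and $\sum\dot\zeta_j^2\lesssim T_0^{-2}$, where $C_\eps\ll T_0\ll R_0$. On each support contained in $[t_1,t_2]$, the function $R(t)$ is comparable to a constant $R_j$. Apply Lemma \ref{local} there, divide by $R_j$, and sum. Using $\|w\|_*\lesssim\delta$ near the two endpoints, we get
\[ \int_{t_1}^{t_2}\frac{\|w\|_*^2}R\,dt\le C\eps\int_{t_1}^{t_2}\frac{X_R^2}R\,dt+\frac{C_\eps}{R(t_1)}+\frac{C_\eps}{R(t_2)} .\]
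This proves \eqref{M1}. For the last claim, use \eqref{Xfacts} and split the sum defining $Z_R^2$ at $2^j=\nu/|\dot R|$. This gives $|\dot R|Z_R^2\lesssim\nu X_R^2+C_\nu|\dot R|^{7/4}$, and we take $\nu$ small.
\end{proof}

The error $Y_R^2$ in \eqref{M1} comes from frequencies of size at most $1/R$, and it carries no small factor. The next lemma controls such frequencies by the solution at a much larger scale.

\begin{lemma}\label{low}
Let $\psi$ be a Schwartz function such that $\hat\psi$ has compact support in $(0,\infty)$ or in $(-\infty,0)$. Let $L,M\ge1$, $S=ML$ and $M\delta^2\le1$. Then, for $|y|\le S$,
\[ \Big|\int w(t_0,x)\,\frac1L\bar\psi\Big(\frac{x-y}L\Big)dx\Big|\le\frac{C_\psi}S\int_{t_0}^{t_0+S}\big(X_S+M\|w\|_*\big)\,dt .\]
\end{lemma}

\begin{proof}
The function $v=e^{i\theta}w(t,\cdot-\xi)$ solves
\[ (i\partial_t-\A)v=-e^{i\theta}\big(N(Q_p+w)-N(Q_p)+i\mu\cdot e\big)(\cdot-\xi). \]
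The right-hand side is $-N(v)$ plus a function whose $L^1$ norm is $O(\|w\|_*)$. Let $\psi_t$ be the solution of $i\partial_t\psi_t=\A\psi_t$ which equals $L^{-1}\psi((x-\xi(t_0)-y)/L)$ at time $t_0$. It is a translate of this function, with speed $1$ or $-1/\eta$. For $t\in[t_0,t_0+S]$ it is thus centered within distance $CS$ of $\xi(t)$, and $|\psi_t|\lesssim L^{-1}b((x-\xi(t))/S)^2$. By \eqref{GN},
\[ \Big|\frac d{dt}\int v\bar\psi_t\Big|\lesssim\frac1L\big(\delta^2X_S+\|w\|_*\big). \]
On the other hand, $|\int v\bar\psi_t|\lesssim X_S$. Indeed, after centering at $\xi(t)$ and rescaling by $S$, the measure $\psi_t\,dx$ becomes $\Psi'\,dx$. Here $\Psi=\Psi_0(M(\cdot-y'))$, $\Psi_0$ is the Schwartz primitive of $\psi$, and $|y'|\le C$. Since $\|\Psi/b\|_{H^{1/2}}\lesssim1$, we have $\|\Psi'/b\|_{H^{-1/2}}\lesssim1$. We conclude by integrating from $t_0$ to $t$, and averaging over $t\in[t_0,t_0+S]$.
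\end{proof}

Finally, we localize the energy and the momentum of $u$. Let $\chi$ be the square of a function of $C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. With $\chi_R=\chi((x-\xi(t))/R)$, set
\[ E_R=\frac12\jb{\A u,\chi_Ru}-\frac14\int\chi_R|u|^4,\qquad P_R=\frac12\jb{Du,\chi_Ru}. \]

\begin{lemma}\label{flux}
If $R(t)\ge1$ and $|\dot R|\le1$, then
\[ \Big|\frac d{dt}E_{R(t)}\Big|+\Big|\frac d{dt}P_{R(t)}\Big|\lesssim\frac{X_R^2}R+R^{-3/2}. \]
\end{lemma}

\begin{proof}
Let $\vartheta\in C_c^\infty(\R\setminus\{0\})$ equal $1$ near the support of $\chi'$, and define $\vartheta_R$ like $\chi_R$. By the decay of $Q_p$ and by \eqref{GN},
\[ [\vartheta_Ru]^2+R^{-1}\|\vartheta_Ru\|^2+\int_{\operatorname{supp}\vartheta_R}|u|^4\lesssim X_R^2+R^{-4}. \]
We split $u=\vartheta_Ru+(1-\vartheta_R)u$. This shows that
\begin{equation}\label{terms}
\jb{Du,\chi_R'u},\qquad\jb{|D|u,\chi_R'u},\qquad\int\chi_R'|u|^4
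\end{equation}
are $O(X_R^2/R+R^{-2})$. The terms containing $\partial_t\chi_R$ are of the same type. Also $\sup_x\int|k_{\chi_R}(x,y)|\,dy\lesssim R^{-2}$. In view of \eqref{virial}, this proves the bound for $P_R$.

The remaining part of the derivative of $E_R$ is
\[ -\tfrac12\jb{[\A,\chi_R]u,i\A u}+\tfrac12\jb{[\A,\chi_R]u,iN(u)} .\]
The first term is a multiple of $\jb{i[\A^2,\chi_R]u,u}$. The operator $\A^2$ is a combination of $D^2$ and $D|D|$, and
\[ [D|D|,\chi_R]=-i\big(\chi_R'|D|+|D|\chi_R'\big)+D[\operatorname{sgn}D,\chi_R]D .\]
The kernel of the last operator is a multiple of $k_{\chi_R}$. So the first term is a combination of \eqref{terms}, up to $O(R^{-2})$.

For the second term, $[\A,\chi_R]$ has norm $O(1/R)$ on $L^4$, by Calder\'on's commutator theorem. Hence $\vartheta_R[\A,\chi_R]\vartheta_R$ contributes $O(R^{-1}\int_{\operatorname{supp}\vartheta_R}|u|^4)$. The rest of $[\A,\chi_R]$ has a kernel bounded by $C(R+|x-y|)^{-2}$. It maps $L^2$ to $L^\infty$ with norm $O(R^{-3/2})$, and $N(u)$ is bounded in $L^1$.
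\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec6}

Let $\Lambda$ be a large power of $2$, depending only on $\eta$. Set $M=\Lambda^5$ and $\eps=M^{-2}$. We then choose $L_0\ge R_0$ large and $\delta$ small. Implicit constants do not depend on these parameters. The time $t_0$ always tends to $+\infty$.

\smallskip
\noindent\emph{Step 1: the flux through large scales is small.} Let $R_*(t)=t^{7/10}$. Then
\[ R_*^{-2}+R_*^{-1}|\dot R_*|^{7/4}\lesssim t^{-49/40}, \]
which is integrable at infinity. By the second form of Proposition \ref{mono}, the bounded function $I_{R_*(t)}(t)$ is increasing up to an error which tends to $0$. So it has a limit $I_\infty$, and $\int^\infty X_{R_*}^2R_*^{-1}dt<\infty$.

For $L\ge L_0$, consider the scale
\begin{equation}\label{pinch}
R(t)=\big(L^{10/7}+|t-t_0|\big)^{7/10},
\end{equation}
which equals $L$ at time $t_0$. The errors in the second form of Proposition \ref{mono} add up to $O(L^{-3/10})$. As $t\to\infty$ we have $R/R_*\to1$, hence $I_{R(t)}(t)\to I_\infty$. Therefore
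\[ I_L(t_0)+\gamma_0\int_{t_0}^\infty\frac{X_R^2}R\,dt\le I_\infty+CL^{-3/10}. \]
We also have $R=R_*$ at the earlier time $(t_0+L^{10/7})/2$. Starting from that time, we get $I_L(t_0)\ge I_\infty-CL^{-3/10}-o(1)$. Altogether,
\begin{equation}\label{step1}
\limsup_{t_0\to\infty}\Big(|I_L(t_0)-I_\infty|+\int_{t_0}^\infty\frac{X_R^2}R\,dt\Big)\lesssim L^{-3/10}.
\end{equation}
Define
\[ n(L)=\limsup_{t_0\to\infty}\int_{|t-t_0|\le\Lambda L}X_L^2\,dt,\qquad \Nn=\sup_{L\ge L_0}L^{-7/10}n(L). \]
Proposition \ref{mono} with the constant scale $L$, together with \eqref{step1}, shows that $\Nn<\infty$.

\smallskip
\noindent\emph{Step 2: $\Nn=0$.} Let $T\ge L_0$. By \eqref{Xfacts} and dominated convergence,
\begin{equation}\label{Zest}
\limsup_{t_0\to\infty}\int_{|t-t_0|\le\Lambda T}Z_T^2\,dt\le\sum_{j\ge0}2^{-3j/4}n(2^jT)\lesssim\Nn T^{7/10}.
\end{equation}
We claim that a better bound holds for $Y_T$:
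\begin{equation}\label{Yest}
\limsup_{t_0\to\infty}\int_{|t-t_0|\le\Lambda T}Y_T^2\,dt\lesssim\Lambda^{-1/20}\Nn T^{7/10}.
\end{equation}

Let $w_{\rm lo}$ be a smooth projection of $w$ on the frequencies $|\sigma|\lesssim\Lambda/T$. At scale $T=1$, the commutator of this projection with $b$ maps $b^{-1}L^2$ to $L^2$ with norm $O(1/\Lambda)$. Hence $Y_T(w-w_{\rm lo})\lesssim\Lambda^{-1/2}X_T$. Treating the region $|x|\ge\Lambda T$ separately, we obtain
\begin{equation}\label{Ysplit}
Y_T^2\lesssim\Lambda^{-1}X_T^2+\sum_{2^j\ge\Lambda}2^{-3j/4}X_{2^jT}^2+\sup_{|x|\le\Lambda T}|w_{\rm lo}|^2 .
\end{equation}
The first two terms satisfy \eqref{Yest}, by the argument used for \eqref{Zest}.

For the third, write $w_{\rm lo}=\sum_Lw_L$, where $L=2^jT/\Lambda$ with $j\ge0$, and $w_L$ has frequencies $|\sigma|\sim1/L$. Let $S=ML$, so that $S\ge\Lambda T$. We apply Lemma \ref{local} with $R=S$ and a cut-off of length $S$, and we use $\|w\|_*\lesssim\log(2S)X_S$. For $L_0$ large, this gives
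\[ \limsup_{t_0\to\infty}\int_{t_0}^{t_0+S}\|w\|_*^2\,dt\lesssim\Big(\eps+C_\eps\frac{\log^2S}{S^2}\Big)n(S)\lesssim M^{-2}n(S). \]
Lemma \ref{low} and the Cauchy--Schwarz inequality now yield
\[ \limsup_{t\to\infty}\sup_{|x|\le\Lambda T}|w_L(t,x)|^2\lesssim\frac{n(S)}S\le\Nn(ML)^{-3/10}. \]
Since $|w_L|\lesssim L^{-1/2}$ at all times, we may sum over $L$. The third term of \eqref{Ysplit} thus contributes at most
\[ C\Lambda T\cdot\Nn(MT/\Lambda)^{-3/10}=C\Lambda^{-1/5}\Nn T^{7/10}. \]
This proves \eqref{Yest}.

Now fix $L\ge L_0$ and $L_1=2^JL$. Apply \eqref{M1} with
\[ R(t)=L+|t-t_0|/\Lambda, \]
on the interval where $R\le L_1$. By \eqref{step1}, the boundary terms are $O(L_1^{-3/10})$ in the limit $t_0\to\infty$. We split the interval into the sets where $T/2\le R\le T$, with $T=2^jL$. On such a set $|t-t_0|\le\Lambda T$, and $|\dot R|=1/\Lambda$. By \eqref{Zest} and \eqref{Yest},
\[ \frac{n(L)}L\lesssim L_1^{-3/10}+\Lambda^{-1/20}\Nn\sum_{j\ge1}(2^jL)^{-3/10}. \]
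Letting $J\to\infty$, we find $\Nn\le C\Lambda^{-1/20}\Nn$. We fix $\Lambda$ so that $C\Lambda^{-1/20}<1$. Since $\Nn$ is finite, $\Nn=0$.

It follows that, for every $L\ge L_0$,
\begin{equation}\label{zero}
\int_{t_0}^{t_0+1}X_L^2\,dt\longrightarrow0 .
\end{equation}
By \eqref{eqw}, $w$ is Lipschitz in time with values in $H^{-1/2}$. Hence $w(t)\rightharpoonup0$ in $H^{1/2}$ as $t\to\infty$. In particular $\|w(t)\|_*\to0$, and $\mu(t)\to0$ by \eqref{mu}.

\smallskip
\noindent\emph{Step 3: convergence of the parameters.} The function $R_*^{-3/2}$ is integrable at infinity. By Step 1 and Lemma \ref{flux}, $E_{R_*(t)}(t)$ and $P_{R_*(t)}(t)$ have limits $E_\infty$ and $P_\infty$. The limits along the scale \eqref{pinch} are the same, because $R/R_*\to1$. Integrating Lemma \ref{flux} along that scale and using \eqref{step1}, we obtain
\begin{equation}\label{EP}
\limsup_{t\to\infty}\big(|E_L(t)-E_\infty|+|P_L(t)-P_\infty|\big)\lesssim L^{-1/14}.
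\end{equation}
By \eqref{zero}, we can choose $t'\in[t,t+1]$ so that $X_L(t')\to0$ as $t\to\infty$. Also $p(t')-p(t)\to0$, since $\mu\to0$. Therefore
\[ E_L(t')=E(Q_{p(t)})+O(L^{-1})+o(1), \]
and likewise for $P$. Letting $L\to\infty$ in \eqref{EP}, we see that $(E,P)(Q_{p(t)})\to(E_\infty,P_\infty)$. By Proposition \ref{solitons}(iv), $p(t)$ converges to some $p_+=(c_+,\omega_+)$, with $|p_+-p_0|\lesssim\delta$. Then $\dot\xi\to c_+$ and $\dot\theta\to\omega_+$.

\smallskip
\noindent\emph{Step 4: strong local convergence.} Let $\tilde\chi_L=\chi(\cdot/L)^{1/2}$, chosen smooth. Since $w\rightharpoonup0$ in $H^{1/2}$, we have $w\to0$ in $L^4_{\rm loc}$. The operator $[\A,\tilde\chi_L]$ is bounded on $L^2$. Hence, for fixed $L$,
\[ E_L(t)=E(Q_{p_+})+O(L^{-1})+\tfrac12\jb{\A(\tilde\chi_Lw),\tilde\chi_Lw}+o(1). \]
As $E(Q_{p_+})=E_\infty$, estimate \eqref{EP} gives
\[ \limsup_{t\to\infty}\|\tilde\chi_Lw(t)\|_{H^{1/2}}^2\lesssim L^{-1/14}. \]
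Any given function of $C_c^\infty$ is supported where $\tilde\chi_L=1$ for large $L$. Letting $L\to\infty$, we conclude that $w(t)\to0$ in $H^{1/2}_{\rm loc}$.

We return to the variables of \eqref{HW}, and set $\beta_+=\beta+(1-\beta)c_+$. Together with Lemma \ref{modulation} and Proposition \ref{solitons}(iv), this proves Theorem \ref{main}. \qed

\end{document}
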